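\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CG}{\mathrm{CG}}
\newcommand{\maj}{\mathrm{maj}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\rsum}{\mathsf{sum}}
\newcommand{\rslot}{\mathsf{slot}}
\newcommand{\rexc}{\mathsf{exc}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Cutting Planes Cannot Polynomially Simulate Branching Proofs}
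\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare two ways of certifying that a polytope in $[0,1]^n$ has no integer
point: branching on general integer disjunctions, also called stabbing planes
(SP), and adding cutting planes (CP). Branching simulates CP, and Beame et al
(ITCS 2018) asked whether it is strictly stronger. Dadush and Tiwari (CCC 2020)
ruled out their candidate for an exponential separation, and Fleming et al (CCC
2021) showed that CP simulates small-coefficient branching with quasi-polynomial
overhead.

We prove that branching is strictly stronger. We construct 3-CNF formulas in $n$
variables that have branching proofs of polynomial length, with all normals in
$\{-1,0,1\}^n$, but require CP refutations of length
$n^{\Omega(\log n/\log\log n)}$. The lower bound allows cuts with arbitrary
coefficients, and it also holds for split cuts and for semantic CP.

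Our second result is that this gap is the largest possible for small
coefficients. Every branching proof of length at most $S$ whose normals have
$\ell_1$ norm at most $S$ can be converted into a CP proof of length
$S^{O(\log S/\log\log S)}$.
\end{abstract}

\section{Introduction}

An integer programming solver that reports infeasibility or optimality has in
effect proved that some polytope contains no integer point. It has two main tools
for this. It can split the polytope and treat the pieces separately, or it can
shrink the polytope by adding inequalities that all its integer points satisfy.
The subject of this paper is whether the second tool can efficiently replace the
first.

The question is already meaningful for SAT. To a CNF formula $\Phi$ in $n$
variables we associate the polytope
\[
K_\Phi := \Big\{\vx \in [0,1]^n : \sum_{x_i \in C} x_i + \sum_{\neg x_i \in C}
(1-x_i) \geq 1 \text{ for every clause } C \text{ of } \Phi\Big\}.
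\]
Its integer points are the satisfying assignments, so each tool gives a
propositional proof system.

\subsection{Branching Proofs}

A \emph{branching proof} for a compact convex set $K \subseteq \R^n$ is a rooted
binary tree. Each inner node carries a disjunction $\va\vx \leq b$ or
$\va\vx \geq b+1$, with \emph{normal} $\va \in \Z^n$ and $b \in \Z$, whose two
sides label the edges to its children. The \emph{relaxation} $K_v$ of a node $v$
consists of the points of $K$ satisfying the labels on the path to $v$, and it
must be empty at every leaf. The \emph{length} of the proof is its number of
nodes. For $K = K_\Phi$, these are the stabbing planes (SP) refutations of Beame
et al~\cite{BFI18}, who showed them to be polynomially equivalent to tree-like
refutations in Kraj\'i\v{c}ek's system R(CP)~\cite{Kra98}.

\subsection{Cutting Planes}

The Chv\'atal-Gomory (CG) cut of $K$ with normal $\va \in \Z^n$ is
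$\va\vx \leq \lfloor \max_{\mathbf{z} \in K} \va\mathbf{z} \rfloor$. For a list
$\CL$ of normals, let $\CG(K,\CL)$ be the set obtained by applying their cuts in
order, each to the set left by the previous ones. If $\CG(K,\CL) = \emptyset$,
then $\CL$ is a \emph{cutting plane (CP) proof} for $K$ of length
$|\CL|$~\cite{Chv73,CCT87}.

Our lower bound also covers two more general systems. A \emph{split cut} of a
polytope $K$ is an inequality valid for the intersection of $K$ with each side of
some integer disjunction. Split cuts include CG, Gomory mixed-integer and
lift-and-project cuts. A \emph{split cut proof} adds such cuts one at a time
until the polytope is empty.

A \emph{semantic CP refutation} of $\Phi$ is a sequence of linear inequalities
with real coefficients, called \emph{lines}, of which the last has no solution in
$\{0,1\}^n$. Each line is either an \emph{axiom}, meaning one of the inequalities
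defining $K_\Phi$, or is implied over $\{0,1\}^n$ by two earlier lines, which may
coincide. Semantic refutations can be exponentially shorter than CP
proofs~\cite{FHL16}.

\subsection{Relative Complexity of Branching and Cutting}

A CG cut comes from a disjunction with one empty side, so a CP proof yields a
branching proof of proportional length~\cite{BFI18}. Beame et al asked whether
the two systems can be separated. They proposed the Tseitin formulas, for which
they had found quasi-polynomial SP refutations.

Later work brought the systems closer together. Dadush and Tiwari~\cite{DT20}
showed that \emph{enumerative} branching proofs convert to CP proofs of at most
twice the length, and obtained quasi-polynomial CP refutations of the Tseitin
formulas. Fleming et al~\cite{FGI21} extended the method to turn any SP
refutation of size $s$, with coefficients bounded by $c$, into a CP refutation of
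size $s(cn)^{\log s}$. Gl\"aser and Pfetsch~\cite{GP24} proved that monotone real
interpolation, the classical source of CP lower bounds~\cite{Pud97}, applies to
branching proofs with quasi-polynomial loss. The standard hard examples for CP
are therefore hard for branching too. These results left open whether CP
simulates SP polynomially.

The same question has been raised in integer programming. If only disjunctions on
single variables are allowed, then on polytopes in $[0,1]^n$ the associated cuts
are at least as efficient as branching~\cite{Das05,BCDJ23}. Basu, Conforti, Di
Summa and Jiang~\cite[Table 1]{BCDJ23} list as open the corresponding comparison
for general disjunctions, that is, between split cuts and general branching.

\subsection{Our Contributions}

We show that no polynomial simulation exists. For small coefficients, we also
determine the worst-case cost of simulation up to a constant factor in the
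exponent.

\subparagraph*{Separating Branching from Cutting Planes} Our main result is the
following.

\begin{theorem}
\label{thm:sep}
There is an explicit infinite family of unsatisfiable 3-CNF formulas $\Phi$, with
$n$ variables and at most $2n$ clauses, such that:
\begin{enumerate}
\item $K_\Phi$ has a branching proof of length $n^{O(1)}$ with all normals in
$\{-1,0,1\}^n$.
\item Every semantic CP refutation of $\Phi$ has
$n^{\Omega(\log n/\log\log n)}$ lines.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:split}
For these formulas, every split cut proof for $K_\Phi$, and in particular every
CP proof, has length $n^{\Omega(\log n/\log\log n)}$.
\end{corollary}

Thus SP and tree-like R(CP) are strictly stronger than CP, and split cuts do not
polynomially simulate branching on polytopes in the unit cube.

\subparagraph*{Sketch of Theorem~\ref{thm:sep}} The formula describes a tree of
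polylogarithmic degree $B$ and depth about $k = \Theta(\log n/\log\log n)$. Each
inner node holds $\log B$ rows of bits, whose majorities select one of its
children. An assignment thus determines an \emph{active} path and leaf. The
formula claims that every leaf has an \emph{excuse}, namely a majority above it
that points elsewhere. A branching proof asks for the majorities along the active
path and then checks the excuse of the leaf it reaches. The excuses, and the
partial sums needed to express majorities by clauses, are stored behind index
gadgets. As a result, a line of a short refutation effectively knows only a few
of them.

For the lower bound, we walk backwards through a refutation with $L$ lines while
holding an assignment that violates the current line. At each line we modify the
assignment, without reducing the violation, so that the line knows nothing about
the active leaf. This prevents the walk from reaching an axiom.

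The difficulty is that the line may favor the current values of the bits. We use
two moves to get around this. A \emph{turn} redirects a node on the active path.
We keep all but one of its rows almost tied, so that a few flips change their
majorities, and we pay for these flips in the row with the largest coefficients.
Turns wear a node out, and it supports only polynomially many. A \emph{refresh}
removes the wear from a node at no cost, by compensating among its siblings. This
is possible for all but $O(\log B \log L)$ of the children of any node. Since $B$
is much larger than this, every turn can be aimed at a path that can be refreshed
all the way down. The wear along the active path then behaves like the digits of
a counter, which runs for $n^{\Omega(k)}$ steps. Each step visits a new line, and
the bound follows.

Our treatment of the index gadgets follows the dag-like lifting method of Garg,
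G\"o\"os, Kamath and Sokolov~\cite{GGKS20}, with spread families as in Lovett et
al~\cite{LMM22}. The idea of discarding a few extreme inputs at each line is also
taken from that method. Forcing small refutations to be very deep is the theme of
the supercritical trade-offs of~\cite{dRF25,GMRS25}. The new part of our argument
is the handling of the majority bits, which cannot be hidden behind gadgets
because the branching proof needs their sums.

\subparagraph*{An Optimal Simulation} Our second result saves a $\log\log$ factor
in the exponent of the simulation of Fleming et al.

\begin{theorem}
\label{thm:sim}
Let $K \subseteq [0,1]^n$ be a compact convex set and let $W \geq 1$, $d \geq 2$
be integers. If $K$ has a branching proof with $s$ leaves whose normals have
$\ell_1$ norm at most $W$, then $K$ has a CP proof of length at most
\[
s\,\big(2^d d^2 W^2\big)^{\lceil \log s/\log d \rceil}.
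\]
For $S \geq \max\{s,W,4\}$ and $d = \lfloor \log S \rfloor$, this is
$S^{O(\log S/\log\log S)}$.
\end{theorem}

By Corollary~\ref{cor:split}, the exponent $\log S/\log\log S$ is optimal.
Conversely, Theorem~\ref{thm:sim} shows that no formulas satisfying part 1 of
Theorem~\ref{thm:sep} can give a better exponent in part 2.

The simulations of~\cite{CCT87,DT20,FGI21} sweep a hyperplane through $K$,
removing one face at a time. Each level of recursion handles one disjunction. We
instead shrink a cross-polytope defined by up to $d$ disjunctions. Each of its
facets lies in a single orthant, and hence decides all of these disjunctions at
once. We can afford $2^d$ facets for $d \approx \log S$, which is why the tree in
Theorem~\ref{thm:sep} needs more than logarithmic degree.

\subsection{Conclusions}

For branching proofs with small coefficients in the unit cube, the worst-case
cost of a CP simulation is $S^{\Theta(\log S/\log\log S)}$. We leave open whether
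branching with exponentially large coefficients can achieve a wider gap. Our
formulas are designed for the separation, and it would be interesting to find the
same behavior in a natural optimization problem. Finally, our lower bound uses
the linearity of the lines in an essential way, and we do not know whether it
extends to systems whose lines are quadratic.

\subsection{Organization}

Section~\ref{sec:prelims} collects notation and three general tools.
Section~\ref{sec:sep} constructs the formulas and proves Theorem~\ref{thm:sep}
and Corollary~\ref{cor:split}. Section~\ref{sec:sim} proves
Theorem~\ref{thm:sim}.

\section{Preliminaries}
\label{sec:prelims}

\subparagraph*{Basic Notation} We write $[m] = \{1,\dots,m\}$, and logarithms are
in base $2$. The \emph{density} of a subset of a finite set is its measure under
the uniform distribution. For a partial map $C$, we write $\dom(C)$ for its
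domain and $|C|$ for the size of the domain.

\subsection{Removing a Face with CG Cuts}

The proof of Theorem~\ref{thm:sim} uses the following result.

\begin{lemma}[{\cite[Lemma 4.1]{DT20}}]
\label{lem:lift}
Let $K \subseteq \R^n$ be a non-empty compact convex set and let $\vc \in \Z^n$.
Suppose $b = \max_{\vx \in K} \vc\vx$ is an integer, and let
$H = \{\vx : \vc\vx = b\}$. For every list $\CL$ of normals, there is a list
$\CL'$ of the same length with $\CG(K,\CL') \cap H = \CG(K \cap H,\CL)$.
\end{lemma}

\begin{corollary}
\label{cor:face}
Let $\ell$ be an affine function with integer coefficients, let $b \in \Z$, and
suppose $\ell \leq b$ on a compact convex set $K$. If
$F = \{\vx \in K : \ell(\vx) = b\}$ has a CP proof of length $N$, then there is a
list $\CL$ of at most $N+1$ normals such that $\ell \leq b-1$ on $\CG(K,\CL)$.
\end{corollary}

\begin{proof}
If $F \neq \emptyset$, first apply the cuts given by Lemma~\ref{lem:lift}. In
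either case we now have a compact set on which $\ell < b$. One more cut, whose
normal is the linear part of $\ell$, gives $\ell \leq b-1$.
\end{proof}

\subsection{Spread Families}

Let $U$ and $Q$ be finite sets, let $r \geq 2$ be an integer and let $m = r^2$.
We call $\alpha \in [m]^U$ a \emph{pointer} and $\beta \in Q^{U \times [m]}$ a
\emph{table}. A \emph{core} is a partial map $C$ from $U$ to $[m]$. We write
$\beta[C]$ for the partial map $u \mapsto \beta_{u,C(u)}$ on $\dom(C)$. In
particular, $\beta[\alpha] \in Q^U$.

\begin{definition}[Spread Family]
A non-empty set $\CF$ of pointers is \emph{spread around} a core $C$ if all its
members extend $C$ and, for every core $C'$ with
$\dom(C') \cap \dom(C) = \emptyset$, at most an $r^{-|C'|}$ fraction of them
extend $C'$.
\end{definition}

\begin{lemma}
\label{lem:spread}
A set $E$ of pointers of density greater than $r^{-\kappa}$ contains a family
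spread around a core of size at most $\kappa$. If $E$ has density at least $1/2$,
then $E$ itself is spread around the empty core.
\end{lemma}

\begin{proof}
Let $E_C$ be the set of members of $E$ extending $C$, and choose $C$ to maximize
$|E_C|\,r^{|C|}$. By maximality, $E_C$ is spread around $C$, and
$|E| \leq |E_C|\,r^{|C|} \leq m^{|U|} r^{-|C|}$. Hence $|C| \leq \kappa$. For the
second statement, note that $2m^{-j} \leq r^{-j}$ for $j \geq 1$.
\end{proof}

The next lemma is a version of the full range lemma of~\cite{GGKS20,LMM22}. We
include a proof for the alphabet $Q$. Its last step is a coupling argument in the
style of McDiarmid~\cite{McD80}.

\begin{lemma}[Full Range]
\label{lem:range}
Let $d \geq 1$ be an integer with $r \geq 2d|Q||U|$. Let $\CF$ be spread around
$C$, and let $\CB$ be a set of tables of density greater than $2^{-d}$, all
having the same restriction $\beta[C] = \rho$. For each $\alpha \in \CF$, let
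$z_\alpha \in Q^U$ extend $\rho$. Then $\beta[\alpha] = z_\alpha$ for some
$\alpha \in \CF$ and $\beta \in \CB$.
\end{lemma}

\begin{proof}
Let $U' = U \setminus \dom(C)$ and
$T_\alpha = \{(u,\alpha_u,z_\alpha(u)) : u \in U'\}$. Say that a set
$Z \subseteq U' \times [m] \times Q$ \emph{succeeds} if it contains some
$T_\alpha$.

First let $Z$ contain each triple independently with probability
$\pi = 1/(d|Q|)$, and put
$\chi = \pi^{-|U'|} \Pr_{\alpha \in \CF}[T_\alpha \subseteq Z]$. Then
$\E\chi = 1$. With $\alpha,\alpha'$ independent and uniform in $\CF$,
\[
\E\chi^2 = \E\,\pi^{-|T_\alpha \cap T_{\alpha'}|}
\leq \sum_{J \subseteq U'} \pi^{-|J|} \Pr\big[\alpha|_J = \alpha'|_J\big]
\leq \Big(1+\frac{1}{\pi r}\Big)^{|U'|} \leq e^{1/2} < 2.
\]
By Cauchy-Schwarz, $Z$ succeeds with probability at least $1/2$.

Now let $Z$ be the union of $d$ independent such sets, so that it fails with
probability at most $2^{-d}$. The sets $Z_{u,i} = \{j : (u,i,j) \in Z\}$ are
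independent, and each contains any given value with probability at most $1/|Q|$.
Replace them one at a time by $\{\beta_{u,i}\}$, for a uniformly random table
$\beta$. No replacement lowers the probability of success. Indeed, each
$T_\alpha$ has at most one triple at the position $(u,i)$. So once all other
positions are fixed, either success is certain, or it occurs exactly when
$Z_{u,i}$ meets a fixed set $V \subseteq Q$. That event has probability at most
$|V|/|Q|$ before the replacement and exactly $|V|/|Q|$ after it.

Hence all but a $2^{-d}$ fraction of the tables satisfy
$\beta[\alpha]|_{U'} = z_\alpha|_{U'}$ for some $\alpha \in \CF$. One of these
tables lies in $\CB$, and for it both sides also agree on $\dom(C)$.
\end{proof}

\subsection{A Scheduling Game}

The counter in our lower bound must keep running when some of its digits are
temporarily unavailable. Consider a game with \emph{levels} $1,\dots,k$. In each
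round, an opponent blocks at most $b$ levels, and we then pick an unblocked one.

\begin{lemma}
\label{lem:game}
For integers $0 \leq b < k$ and $R \geq 1$, we have a strategy for $R^{k-b}$
rounds with the following guarantee. For every level $i$, any stretch of
consecutive rounds in which no level smaller than $i$ is picked contains at most
$2^k R$ picks of $i$.
\end{lemma}

\begin{proof}
We use induction on $k$. If $k = b+1$, there are only $R$ rounds and any strategy
works. Otherwise, we repeat the following two phases until $R^{k-b}$ rounds have
passed.
\begin{enumerate}
\item Run the strategy for $(k-1,b)$ on levels $2,\dots,k$ for $R^{k-1-b}$
rounds.
\item While level $1$ is blocked, run the strategy for $(k-1,b-1)$ on levels
$2,\dots,k$. In the first round in which level $1$ is unblocked, pick it and end
the phase.
\end{enumerate}
While level $1$ is blocked, we have $b \geq 1$ and at most $b-1$ other levels are
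blocked. The strategy used in phase 2 is therefore applicable, and it lasts for
up to $R^{k-b}$ rounds. Every pick of level $1$ follows a complete phase 1, so
there are at most $R$ such picks. A stretch with no pick of level $1$ meets at
most two runs of the smaller strategies, which gives the bound
$2 \cdot 2^{k-1}R$ for the other levels.
\end{proof}

\section{Separating Branching Proofs from Cutting Planes}
\label{sec:sep}

We first define the formulas and give their branching proofs. The lower bound
then has two steps, which deal with the majority bits and the index gadgets
respectively. Subsection~\ref{subsec:proof} combines them.

Throughout, $k$ is a sufficiently large multiple of $4$, and
\begin{gather*}
h = \lceil 3\log k \rceil, \qquad B = 2^h, \qquad M = B^{k+1}, \qquad
\kappa = k/4, \\
P = M^3+1, \qquad Q = \{0,\dots,P\}, \qquad r = M^{10}, \qquad m = r^2.
\end{gather*}
Note that $P$ is odd, $B \geq k^3$ and $\log M = \Theta(k \log k)$.

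\subsection{The Formulas}

\subparagraph*{The Routing Tree} The routing tree is the complete $B$-ary tree
with its root at depth $0$ and its $M$ leaves at depth $k+1$. The children of an
inner node $v$ are written $v\sigma$, for $\sigma \in \{0,1\}^h$. Each inner node
has a \emph{selector} $\xi_v$, which is an $h \times P$ matrix of Boolean
variables $\xi_{v,g,p}$. We write $\xi$ for an assignment to all selectors, and
we put $S_{v,g,p} = \sum_{p' \leq p} \xi_{v,g,p'}$.

Let $\maj(\xi_v) \in \{0,1\}^h$ be the vector of row majorities. The
\emph{active path} starts at the root, passes from each inner node $v$ to the
child $v\,\maj(\xi_v)$, and ends at the \emph{active leaf}.

An \emph{excuse} for a leaf $\lambda$ is a pair $(v,g)$, where $v$ is a proper
ancestor of $\lambda$ and $g \in [h]$. Let $v\sigma$ be the child of $v$ on the
way to $\lambda$. The excuse is \emph{true} for $\xi$ if
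$\maj(\xi_v)_g \neq \sigma_g$. A leaf has a true excuse if and only if it is not
active.

\subparagraph*{Registers and Constraints} We introduce a set $U$ of
\emph{registers} with values in $Q$. An inner node $v$ owns the registers
$\rsum_{v,g,p}$, for $g \in [h]$ and $p \in [P]$. A leaf $\lambda$ owns a
register $\rslot_\lambda$ and registers $\rexc_{\lambda,j}$, for $j \in Q$. The
value of $\rexc_{\lambda,j}$ \emph{names} an excuse for $\lambda$, through a
fixed map from $Q$ onto the $(k+1)h$ excuses. We have $|U| \leq M^5$. The
constraints are as follows.
\begin{itemize}
\item[(F1)] For all $v,g,p$: $\rsum_{v,g,p} = \rsum_{v,g,p-1} + \xi_{v,g,p}$,
where $\rsum_{v,g,0}$ is the constant $0$.
\item[(F2)] For every leaf $\lambda$, every $j \in Q$ and every excuse $(v,g)$
for $\lambda$, with $\sigma$ as above: if $\rslot_\lambda = j$ and
$\rexc_{\lambda,j}$ names $(v,g)$, then
$\mathbf{1}[\rsum_{v,g,P} > P/2] \neq \sigma_g$.
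\end{itemize}
Each constraint involves at most three registers and at most one selector bit.

\subparagraph*{Encoding as a 3-CNF} The register values are given by
$\beta[\alpha]$, for a pointer $\alpha$ and a table $\beta$. Each $\alpha_u$ and
each $\beta_{u,i}$ is written in unary. That is, a quantity with $d$ possible
values gets \emph{code variables} $y_1,\dots,y_{d-1}$, and its $j$-th value is
expressed by the term $y_{j-1} \wedge \neg y_j$, where $y_0 = 1$ and $y_d = 0$.
The \emph{standard code} of the $j$-th value has $y_l = 1$ exactly for $l < j$,
and it satisfies only the $j$-th term. The \emph{guard} $[u,i,j]$ is the
conjunction of the terms for $\alpha_u = i$ and $\beta_{u,i} = j$. It has at most
four literals.

For each constraint, each violating assignment to its registers and selector bit,
and each choice of $\alpha_u$ for those registers, we form a \emph{long clause}.
It negates the conjunction of the corresponding guards and selector literal.
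Write it as $\ell_1 \vee \dots \vee \ell_w$, with the pointer literals first and
the table literals last. The formula $\Phi$ contains, for each long clause, the
chain
\[
(\ell_1 \vee \eta_1),\quad (\neg\eta_1 \vee \ell_2 \vee \eta_2),\quad \dots,\quad
(\neg\eta_{w-1} \vee \ell_w),
\]
with new variables $\eta_j$. In addition, each code variable $y$ has $P$ copies
$y'$, and $\Phi$ contains the clauses $\neg y \vee y'$ and $y \vee \neg y'$. The
copies serve only to keep the normals of the branching proof in $\{-1,0,1\}^n$.

The number $n$ of variables satisfies $M \leq n \leq M^{O(1)}$, and there are at
most $2n$ clauses. In particular,
\begin{equation}
\label{eq:k}
M = n^{\Theta(1)} \qquad \text{and} \qquad k = \Theta(\log n/\log\log n).
\end{equation}

\begin{lemma}
\label{lem:standard}
Every triple $(\xi,\alpha,\beta)$ can be extended to a \emph{standard assignment}
of the variables of $\Phi$ so that:
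\begin{enumerate}
\item Any linear function of the standard assignment has the form
$f(\xi) + f'(\alpha) + f''(\beta)$, with $f$ linear.
\item The copy clauses are satisfied, and a clause arising from a constraint is
falsified only if $(\xi,\beta[\alpha])$ violates that constraint.
\end{enumerate}
\end{lemma}

\begin{proof}
Use standard codes, and set each copy equal to its original. In a chain with
pointer literals $\ell_1,\dots,\ell_d$, set
$\eta_j = \neg(\ell_1 \vee \dots \vee \ell_j)$ for $j \leq d$, and
$\eta_j = \ell_{j+1} \vee \dots \vee \ell_w$ for $j > d$. The selector literal,
if present, is $\ell_{d+1}$. Hence every variable other than a selector bit
depends only on $\alpha$ or only on $\beta$, which gives part 1. The clause of
the chain containing $\ell_{d+1}$ has the same truth value as the long clause,
and the other clauses of the chain are true. This gives part 2.
\end{proof}

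\subsection{A Short Branching Proof}

\begin{lemma}
\label{lem:upper}
$K_\Phi$ has a branching proof of length $M^{O(1)}$ with all normals in
$\{-1,0,1\}^n$.
\end{lemma}

\begin{proof}
The inequality of each long clause is the sum of the inequalities of its chain,
so it is valid on $K_\Phi$. Each copy equals its original on $K_\Phi$. To
\emph{read} a register $u$, we branch on the code variables of $\alpha_u$ in
order until the term for some value $i$ is fixed to true, and then do the same
for $\beta_{u,i}$. This creates $m|Q|$ branches. In each of them some guard
$[u,i,j]$ is fixed to true, and we say that the value read is $j$.

For a guard $\gamma$, let $\nu_\gamma$ be the sum of $1-\ell$ over its literals
$\ell$, viewed as an affine function. The first part of the proof establishes the
inequalities
\begin{equation}
\label{eq:link}
\pm(S_{v,g,p} - j) \leq P\,\nu_\gamma \qquad
\text{for all guards } \gamma = [\rsum_{v,g,p},i,j],
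\end{equation}
one at a time, in order of increasing $p$. We write $Py$ as the sum of the copies
of $y$, so that the normals lie in $\{-1,0,1\}^n$. To establish an inequality, we
branch on it, refute the side $\pm(S_{v,g,p} - j) \geq P\nu_\gamma + 1$, and
continue on the other side.

The refutation first branches on the variables of $\gamma$. Since
$|S_{v,g,p} - j| \leq P$, every branch with a false literal is empty. In the
remaining branch $\nu_\gamma = 0$. There we read $\rsum_{v,g,p-1}$ and obtain a
value $j'$, taking $j' = 0$ if $p = 1$. The earlier inequalities force
$S_{v,g,p-1} = j'$. Finally we branch on $\xi_{v,g,p}$. If
$j \neq j' + \xi_{v,g,p}$, a long clause from (F1) is violated. Otherwise
$S_{v,g,p} = j$, which contradicts $\pm(S_{v,g,p} - j) \geq 1$. Each inequality
thus costs $O(m|Q|)$ nodes.

The second part follows the routing tree. At a node $v$, we branch on
$S_{v,g,P} \leq (P-1)/2$ or $S_{v,g,P} \geq (P+1)/2$ for each $g \in [h]$, and
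pass to the child that the answers select. This creates one branch for each leaf
$\lambda$. In that branch we read $\rslot_\lambda$ and obtain $j$, read
$\rexc_{\lambda,j}$ and obtain an excuse $(v,g)$, and read $\rsum_{v,g,P}$ and
obtain $j'$. By~\eqref{eq:link}, $S_{v,g,P} = j'$ on the current relaxation.
Either this contradicts the branching decision made for $(v,g)$, or a long clause
from (F2) is violated. This part has $O(M(m|Q|)^3)$ nodes.
\end{proof}

\subsection{Step 1: Rerouting the Active Path}
\label{subsec:step1}

Suppose, for a contradiction, that $\Phi$ has a semantic CP refutation with
$L \leq M^{k/2}$ lines. We identify a triple with its standard assignment. By
Lemma~\ref{lem:standard}, the triples violating line $t$ are described by
\begin{equation}
\label{eq:line}
f_t(\xi) + f'_t(\alpha) + f''_t(\beta) > \theta_t,
\end{equation}
where $f_t$ is linear. In this step we show how to move the active path without
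decreasing $f_t$. Put $D = \frac{k}{2}\log M + 1$ and $\Lambda = 2^k M$. Since
$D = O(k^2 \log k)$ and $M \geq k^{3k}$, for large $k$ we have
\begin{equation}
\label{eq:params}
L \leq 2^{D-1}, \qquad 100hD + \kappa < B/2, \qquad 20h\Lambda^2 \leq P.
\end{equation}

\subparagraph*{Columns} Let $v$ have depth at most $k-1$. For $g \in [h]$ and
$p \in [P]$, the $B$ bits $(\xi_{v\sigma,g,p})_{\sigma}$ form a \emph{column
below $v$}. The columns partition all selector bits other than those of the root.
When $\omega \in \{0,1\}^B$ is a value of a given column, we write $f_t(\omega)$
for its contribution to $f_t$.

For each column separately, define $G_0 = \{0,1\}^B$ and, for $t \in [L]$,
\[
\Up_t(\omega) = \{\omega' \in G_{t-1} : f_t(\omega') \geq f_t(\omega)\}, \qquad
G_t = \{\omega \in G_{t-1} : |\Up_t(\omega)| \geq 2^{B-D}\}.
\]
If $\omega$ minimizes $f_t$ on $G_{t-1} \setminus G_t$, then
$G_{t-1} \setminus G_t \subseteq \Up_t(\omega)$. So each step removes fewer than
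$2^{B-D}$ values, and $|G_L| > 2^{B-1}$. In particular, every coordinate takes
both values on every $G_t$. We call $\xi$ \emph{$t$-good} if each of its columns
lies in the corresponding set $G_t$. A $t$-good assignment is $t'$-good for all
$t' \leq t$.

\subparagraph*{Slopes} Fix $t \in [L]$ and an inner node $v$ other than the root.
For a bit $\xi_{v,g,p}$ and $\epsilon \in \{0,1\}$, let $\phi_{g,p}(\epsilon)$ be
the maximum of $f_t(\omega)$ over the values $\omega \in G_{t-1}$ of its column
in which this bit equals $\epsilon$. The \emph{slope} of the bit is
\[
c_{g,p} = \phi_{g,p}(1) - \phi_{g,p}(0).
\]
In each row $g$, we call the $(P+1)/2$ positions with the smallest $|c_{g,p}|$
\emph{low}, breaking ties in a fixed way, and the others \emph{high}. These
notions depend on $t$ and $v$, but not on the assignment $\xi$. We can therefore
choose one row of bits that suits all of them.

\begin{lemma}
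\label{lem:reference}
There is a row $\zeta \in \{0,1\}^P$ with exactly $(P+1)/2$ ones such that, for
all $t,v,g$, each of the following classes has at least $P/8$ positions:
\begin{enumerate}
\item the low positions $p$ with $\zeta_p = 0$;
\item the low positions $p$ with $\zeta_p = 1$;
\item the high positions $p$ with $c_{g,p}(1-2\zeta_p) = |c_{g,p}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\zeta \in \{0,1\}^P$ uniformly. The size of each class stochastically
dominates a binomial variable with parameters $(P-1)/2$ and $1/2$. By Hoeffding's
inequality, it is less than $P/8$ with probability at most $e^{-P/20}$. There are
at most $3LMh$ classes. The row has exactly $(P+1)/2$ ones with probability at
least $1/(P+1)$, which exceeds $3LMh\,e^{-P/20}$.
\end{proof}

\subparagraph*{Wear} The \emph{margin} of a row with $a$ ones is
$|a - P/2| + 1/2$. One flip changes the margin by at most $1$. A row of margin
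$\mu$ can be given margin $1$ and either majority by at most $\mu$ flips, all in
the same direction. Let $\mu(\xi_v)$ be the sum of the margins of the rows of
$\xi_v$, and let $\delta(\xi_v)$ be the sum of their Hamming distances to
$\zeta$.

\begin{definition}[Wear]
The selector $\xi_v$ has \emph{wear at most $j$} if
\[
\mu(\xi_v) \leq h(j+1) \qquad \text{and} \qquad
\delta(\xi_v) \leq P/50 + h(j+1)^2.
\]
\end{definition}

We now give the two moves.

\begin{lemma}[Turn]
\label{lem:turn}
Let $\xi$ be $t$-good, let $v$ be an inner node other than the root, and suppose
$\xi_v$ has wear at most $j \leq \Lambda-1$. Let $A \subseteq \{0,1\}^h$ with
$|A| > B/2$. Then the columns below the parent of $v$ can be changed, within
their sets $G_{t-1}$ and without decreasing $f_t(\xi)$, so that
$\maj(\xi_v) \in A$ and $\xi_v$ has wear at most $j+1$.
\end{lemma}

\begin{proof}
By~\eqref{eq:params}, each class of Lemma~\ref{lem:reference} contains at least
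\[
P/8 - \delta(\xi_v) \geq P/8 - P/50 - h\Lambda^2 \geq h\Lambda \geq \mu(\xi_v)
\]
positions at which the corresponding row of $\xi_v$ agrees with $\zeta$. We flip
only such positions.

Let $\tau_g$ be the largest $|c_{g,p}|$ over the low positions of row $g$, and
let $g^*$ maximize $\tau_g$. Since $|A| > B/2$, the set $A$ contains two vectors
that differ only in coordinate $g^*$. In each row $g \neq g^*$, flip positions of
class 1 or 2 so that the row gets margin $1$ and the majority these two vectors
prescribe. The total number $N$ of flips is at most the sum of the old margins of
these rows. Then flip $N$ positions of class 3 in row $g^*$.

The majority vector is now in $A$, whatever the majority of row $g^*$ is. The
value of $\mu(\xi_v)$ has grown by at most $h-1$, and $\delta(\xi_v)$ has grown
by at most $2N \leq 2h(j+1)$. So the wear is at most $j+1$.

It remains to set the other bits of the affected columns. When we flip a bit from
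$\epsilon$ to $1-\epsilon$, we replace its whole column by a value in $G_{t-1}$
attaining $\phi_{g,p}(1-\epsilon)$. Different bits of $\xi_v$ lie in different
columns, so these replacements are compatible. The old value of the column
contributed at most $\phi_{g,p}(\epsilon)$, so $f_t$ changes by at least
$c_{g,p}(1-2\epsilon)$. This is at least $-\tau_{g^*}$ for each of the first $N$
flips, and at least $\tau_{g^*}$ for each of the last $N$. Hence $f_t$ does not
decrease.
\end{proof}

\begin{lemma}[Refresh]
\label{lem:refresh}
Let $\xi$ be $t$-good and let $v$ have depth at most $k-1$. All but at most
$100hD$ children $w$ of $v$ are \emph{flexible}, in the following sense. For
every $\sigma \in \{0,1\}^h$, each column $\omega$ below $v$ can be replaced by a
member of $\Up_t(\omega)$ so that $\maj(\xi_w) = \sigma$ and $\xi_w$ has wear
$0$.
\end{lemma}

\begin{proof}
Call a bit of a column $\omega$ \emph{stuck} if it is constant on
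$\Up_t(\omega)$. As $|\Up_t(\omega)| \geq 2^{B-D}$, each column has at most $D$
stuck bits. There are $hP$ columns below $v$, so at most $100hD$ children have
more than $P/100$ stuck bits in their selectors.

Let $w$ be any other child. The bits of $\xi_w$ lie in different columns, so
those that are not stuck can be set independently. First set them to agree with
$\zeta$. A row with $a$ stuck bits then has margin at most $a+1$. Among its other
positions, at least $(P-1)/2 - a \geq a+1$ hold each value. So at most $a+1$
further flips give it margin $1$ and the desired majority. In the end,
$\mu(\xi_w) = h$ and $\delta(\xi_w) \leq 2P/100 + h$.
\end{proof}

\begin{lemma}[Rerouting]
\label{lem:reroute}
Let $\xi$ be $t$-good, and let $v$ be the node of depth $i \in [k]$ on its active
path. Suppose that $\xi_v$ has wear at most $j \leq \Lambda-1$, and that at most
$\kappa$ children of $v$ are declared forbidden. Then there is a $(t-1)$-good
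$\xi'$ with $f_t(\xi') \geq f_t(\xi)$ such that:
\begin{enumerate}
\item The active path of $\xi'$ passes through a child $w$ of $v$ that is not
forbidden.
\item $\xi'$ differs from $\xi$ only at nodes of depth $i$ or $i+1$ and at
descendants of $w$.
\item $\xi'_v$ has wear at most $j+1$, and all deeper selectors on the new active
path have wear $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard all leaves as flexible. By Lemma~\ref{lem:refresh} and~\eqref{eq:params},
more than $B/2$ children of $v$ are flexible and not forbidden. Use
Lemma~\ref{lem:turn} to make $v$ select one of them, say $w$. Choose a path of
flexible nodes from $w$ to a leaf, and refresh each inner node on it so that it
selects its successor. These operations act on the columns below distinct nodes,
so they do not interfere. None of them decreases $f_t$, and all columns end up in
their sets $G_{t-1}$. Finally, each operation changes only the selectors of the
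node being turned or refreshed and of its siblings.
\end{proof}

\subsection{Step 2: Limiting the Registers Known to a Line}
\label{subsec:step2}

We next discard a few pointers and tables for each line. Let $X_0$ be the set of
all pointers. For $t \in [L]$, let $X_t$ consist of those $\alpha \in X_{t-1}$
that extend a core $C$, with $|C| \leq \kappa$, such that
\begin{equation}
\label{eq:X}
\{\alpha' \in X_{t-1} : f'_t(\alpha') \geq f'_t(\alpha)\}
\text{ contains a family spread around } C.
\end{equation}
For each $\alpha \in X_t$, fix one such core $C_t(\alpha)$. Its domain plays the
role of the registers known to line $t$.

Let $Y_0$ be the set of all tables. Let $Y_t$ consist of those
$\beta \in Y_{t-1}$ such that, for every core $C$ with $|C| \leq \kappa$,
\begin{equation}
\label{eq:Y}
\{\beta' \in Y_{t-1} : \beta'[C] = \beta[C],\ f''_t(\beta') \geq f''_t(\beta)\}
\text{ has density at least } 2^{-M}.
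\end{equation}
Here density is measured in the set of all tables. Since
$2(M+1)|Q||U| \leq 8M^9 \leq r$, Lemma~\ref{lem:range} applies to these sets with
$d = M+1$.

\begin{lemma}
\label{lem:dense}
$X_L$ and $Y_L$ have density at least $1/2$.
\end{lemma}

\begin{proof}
Suppose $X_{t-1} \setminus X_t$ has density greater than $r^{-\kappa}$. By
Lemma~\ref{lem:spread}, it contains a family spread around a core of size at most
$\kappa$. A member of this family minimizing $f'_t$ satisfies~\eqref{eq:X} and so
lies in $X_t$, a contradiction. The total density of discarded pointers is thus
at most $Lr^{-\kappa} \leq M^{-2k}$.

For tables, fix $t$, $C$ and $\rho$, and consider those $\beta \in Y_{t-1}$ with
$\beta[C] = \rho$ for which~\eqref{eq:Y} fails at $C$. They all lie in the
set~\eqref{eq:Y} of the one among them minimizing $f''_t$, so they have density
less than $2^{-M}$. There are at most $L(|U|m|Q|+1)^\kappa = M^{O(k)}$ choices of
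$(t,C,\rho)$, and $M^{O(k)}2^{-M} \leq 1/2$.
\end{proof}

The registers known to the current line will always hold values of the following
kind.

\begin{definition}[Safe Assignment]
A partial assignment $\rho$ to the registers is \emph{safe} for $\xi$ if:
\begin{enumerate}
\item Every $\rsum_{v,g,p}$ assigned by $\rho$ has the value that $S_{v,g,p}$
takes under $\xi$.
\item Whenever $\rho$ assigns $j$ to $\rslot_\lambda$ and also assigns
$\rexc_{\lambda,j}$, the excuse $(v,g)$ that it names is true for $\xi$.
\end{enumerate}
The nodes $v$ occurring in these conditions are \emph{locked} by $\rho$.
\end{definition}

We record some immediate consequences. Restrictions of safe assignments are safe.
A safe assignment to all the registers of a constraint (F1) or (F2) satisfies
that constraint. Whether $\rho$ is safe depends only on the selectors of the
locked nodes. There are at most $|\rho|$ locked nodes, and each of them either
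owns a register in $\dom(\rho)$ or is an ancestor of a node that does.

\begin{lemma}
\label{lem:extend}
Let $\rho$ be safe for $\xi$ with $|\rho| \leq \kappa$, and suppose $\rho$
assigns no register of the active leaf. For every $I \subseteq U$ with
$|I| \leq 2\kappa$, there is $z \in Q^U$ extending $\rho$ such that $z|_I$ is
safe for $\xi$.
\end{lemma}

\begin{proof}
Give every register $\rsum_{v,g,p}$ its correct value. Now let $\lambda$ be an
inactive leaf. If $\rslot_\lambda$ is unassigned, give it a value $j$ for which
$\rexc_{\lambda,j}$ is unassigned, which is possible as $|Q| > \kappa$. In either
case, let $j$ be the value of $\rslot_\lambda$. If $\rexc_{\lambda,j}$ is
unassigned, let it name a true excuse. Otherwise $\rho$ assigned both registers,
and the excuse is true already. For the active leaf $\lambda$, give
$\rslot_\lambda$ a value $j$ with $\rexc_{\lambda,j} \notin I$, which is possible
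as $|Q| > 2\kappa$. Assign all remaining registers arbitrarily.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sep}}
\label{subsec:proof}

Part 1, and with it the unsatisfiability of $\Phi$, is Lemma~\ref{lem:upper}.
By~\eqref{eq:k}, part 2 follows once we contradict the assumption
$L \leq M^{k/2}$ made in subsection~\ref{subsec:step1}.

A \emph{position at line $t$} is a triple $(\xi,\alpha,\beta)$ violating line $t$
such that $\xi$ is $t$-good, $\alpha \in X_t$, $\beta \in Y_t$, and
$\beta[C_t(\alpha)]$ is safe for $\xi$. We will move between positions while
following the strategy of Lemma~\ref{lem:game}, with $b = 2\kappa = k/2$ and
$R = M$. This strategy lasts for $M^{k/2} \geq L$ rounds. Let $j_i$ be the number
of picks of level $i$ since the last pick of a smaller level, or since the start
if there was none. We maintain the invariant
\begin{equation}
\label{eq:invariant}
\text{for each } i \in [k], \text{ the selector at depth } i
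\text{ on the active path has wear at most } j_i.
\end{equation}

\subparagraph*{The Initial Position} Take the path that always passes to the
child indexed by $(1,\dots,1)$, and set every row of every selector on it to
$\zeta$. This path is then active and its selectors have wear $0$. We have
prescribed at most one bit in each column, so we can complete this to an $L$-good
assignment $\xi$.

For each $\alpha \in X_L$, let $z_\alpha$ be given by Lemma~\ref{lem:extend} with
$\rho$ empty and $I = \dom(C_L(\alpha))$. By Lemmas~\ref{lem:dense}
and~\ref{lem:spread}, the set $X_L$ is spread around the empty core and $Y_L$ has
density at least $1/2$. Lemma~\ref{lem:range} then gives $\alpha \in X_L$ and
$\beta \in Y_L$ with $\beta[\alpha] = z_\alpha$. Every triple violates the last
line, so $(\xi,\alpha,\beta)$ is a position at line $L$.

\subparagraph*{Moving the Selectors} Let $(\xi,\alpha,\beta)$ be a position at
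line $t$, and put $C = C_t(\alpha)$ and $\rho = \beta[C]$. We play one round of
the game, in which level $i$ is blocked if $\rho$ locks a node of depth $i$ or
$i+1$. At most $2\kappa$ levels are blocked. Let $i$ be the level picked by the
strategy, and let $v$ be the node of depth $i$ on the active path.
Lemma~\ref{lem:game} guarantees that $j_i \leq \Lambda-1$ just before this pick.

Forbid a child of $v$ if it or one of its descendants owns a register in
$\dom(\rho)$. At most $\kappa$ children are forbidden, so
Lemma~\ref{lem:reroute} gives an assignment $\xi'$ and a child $w$. By parts 2
and 3 of that lemma, \eqref{eq:invariant} is maintained.

No locked node has depth $i$ or $i+1$, because level $i$ is unblocked. No locked
node descends from $w$, because $w$ is not forbidden. Hence the locked selectors
are unchanged, and $\rho$ is safe for $\xi'$. Moreover, the new active leaf lies
in the subtree of $w$, so $\rho$ assigns none of its registers.

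\subparagraph*{Moving the Registers} Let $\CF \subseteq X_{t-1}$ be a family as
in~\eqref{eq:X}, and let $\CB \subseteq Y_{t-1}$ be the set in~\eqref{eq:Y}. For
all $\alpha' \in \CF$ and $\beta' \in \CB$, the triple $(\xi',\alpha',\beta')$
violates line $t$, since none of the three terms in~\eqref{eq:line} has
decreased.

Suppose first that line $t$ is an axiom. As it is violated by a standard
assignment, it is a clause arising from a constraint. Let $I$ be the set of at
most three registers of this constraint, and take $z$ from
Lemma~\ref{lem:extend}, applied to $\rho$ and $\xi'$. Lemma~\ref{lem:range} gives
$\alpha' \in \CF$ and $\beta' \in \CB$ with $\beta'[\alpha'] = z$. Since $z|_I$
is safe, the constraint holds. By Lemma~\ref{lem:standard}, the triple
$(\xi',\alpha',\beta')$ then satisfies line $t$, a contradiction.

So line $t$ is implied by two earlier lines $t_1,t_2$. For $\alpha' \in \CF$, put
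\[
I(\alpha') = \dom(C_{t_1}(\alpha')) \cup \dom(C_{t_2}(\alpha')).
\]
This is defined because $X_{t-1} \subseteq X_{t_1} \cap X_{t_2}$, and it has size
at most $2\kappa$. By Lemma~\ref{lem:extend}, there is $z_{\alpha'}$ extending
$\rho$ whose restriction to $I(\alpha')$ is safe for $\xi'$.
Lemma~\ref{lem:range} gives $\alpha' \in \CF$ and $\beta' \in \CB$ with
$\beta'[\alpha'] = z_{\alpha'}$.

The triple $(\xi',\alpha',\beta')$ violates line $t$, and hence violates some
line $t' \in \{t_1,t_2\}$. Since $t' \leq t-1$, the assignment $\xi'$ is
$t'$-good, $\alpha' \in X_{t'}$ and $\beta' \in Y_{t'}$. Finally,
$\beta'[C_{t'}(\alpha')]$ is a restriction of $z_{\alpha'}|_{I(\alpha')}$, so it
is safe for $\xi'$. We have reached a position at line $t'$.

Each of the first $L$ rounds therefore leads to a position at a strictly earlier
line. This is impossible in a refutation with $L$ lines. \qed

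\subsection{Proof of Corollary~\ref{cor:split}}

We convert a split cut proof of length $N$ into a semantic CP refutation with
$O(n(N+1))$ lines. As in Dash~\cite{Das10}, the point is that a split cut follows
from just two aggregated inequalities.

Consider a cut and one side of its disjunction. The system formed by the current
inequalities, this side, and the strict negation of the cut has no real solution.
By Helly's theorem and Farkas's lemma, some non-negative combination of at most
$n+1$ of its members is contradictory. Let $I_1$ be the part of this combination
that comes from the current inequalities. Then $I_1$ and the chosen side together
imply the cut. Define $I_2$ in the same way for the other side.

Both $I_1$ and $I_2$ can be derived in $O(n)$ lines. Every integer point lies on
one of the two sides, so $I_1$ and $I_2$ imply the cut over $\{0,1\}^n$. Once the
polytope is empty, another $O(n)$ lines derive $0 \leq -1$. The corollary now
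follows from Theorem~\ref{thm:sep}. \qed

\section{Simulating Branching Proofs by Cutting Planes}
\label{sec:sim}

In this section we prove the matching upper bound. Its first stage uses the idea
of Fleming et al~\cite{FGI21} of slicing off the side of a disjunction that has a
small subtree. The second stage deals with all disjunctions that have two large
subtrees simultaneously.

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Let $\Gamma = 2^d d^2 W^2$. We prove by induction on $j$, for all $K$ at once,
that if $s \leq d^j$ then $K$ has a CP proof of length at most $s\Gamma^j$. For
$j = 0$ the tree is a single leaf, so $K$ is empty. Now let $j \geq 1$.

If one side of a disjunction contains $[0,1]^n$, we may replace the subtree at
that node by the subtree for that side. So assume this never happens. For a node
$v$ with disjunction $\va\vx \leq b$ or $\va\vx \geq b+1$, put
\[
\ell_v^0(\vx) = b+1-\va\vx, \qquad \ell_v^1(\vx) = \va\vx - b.
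\]
The two sides are $\ell_v^0 \geq 1$ and $\ell_v^1 \geq 1$, and
$\ell_v^0 + \ell_v^1 = 1$. By our assumption, the minimum of each function over
the cube is an integer less than $1$. As $\|\va\|_1 \leq W$, both functions are
at most $W$ on the cube.

Let $s_v$ be the number of leaves in the subtree of $v$. Call $v$ \emph{heavy} if
$s_v > d^{j-1}$, and \emph{light} otherwise. If the root is light, we are done by
induction. Otherwise, the heavy nodes form a subtree containing the root. Call a
node with two heavy children a \emph{fork}. The heavy nodes without heavy
children have disjoint subtrees, so there are at most $d-1$ of them, and hence at
most $d-2$ forks. Let $V$ consist of the forks and the root, so that
$1 \leq |V| \leq d-1$.

\subparagraph*{Refuting a Set that Decides the Forks} Let $F \subseteq K$ be a
compact convex set that lies on one side of the disjunction of each $v \in V$. We
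claim that $F$ has a CP proof of length at most $2Ws\Gamma^{j-1}$.

We walk down from the root, applying cuts so that the current set is contained in
the relaxation of the current node. At a fork, we pass to the child whose side
contains $F$. Any other heavy node has a light child $w$, whose side is
$\ell \geq 1$, say. For $b = W,\dots,1$ in turn, we have $\ell \leq b$ on the
current set, and the face $\ell = b$ of this set lies in $K_w$. The subtree of
$w$ is thus a branching proof for the face. By induction and
Corollary~\ref{cor:face}, at most $s_w\Gamma^{j-1} + 1$ cuts yield
$\ell \leq b-1$. In the end $\ell \leq 0$, which is the other side of the
disjunction, and we pass to the sibling of $w$. On reaching a light node, we
finish by induction.

Each light subtree used costs at most $2Ws_w\Gamma^{j-1}$ cuts, where $w$ is its
root. These subtrees are disjoint, so the claim follows.

\subparagraph*{Shrinking the Cross-Polytope} For $\epsilon \in \{0,1\}^V$, let
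$\ell_\epsilon = \sum_{v \in V} \ell_v^{\epsilon_v}$. All these functions are at
most $dW$ on $K$. We proceed in rounds $b = dW,\dots,1$. Round $b$ starts with
every $\ell_\epsilon \leq b$ valid on the current set, and improves these bounds
to $b-1$ one at a time.

To improve the bound for $\epsilon$, let $F$ be the face $\ell_\epsilon = b$ of
the current set. Fix $v \in V$, and let $\epsilon'$ differ from $\epsilon$ only
at $v$. On $F$ we have $\ell_{\epsilon'} \leq b = \ell_\epsilon$. This says that
$\ell_v^{1-\epsilon_v} \leq \ell_v^{\epsilon_v}$, or equivalently
$\ell_v^{\epsilon_v} \geq 1/2$. One CG cut strengthens this to
$\ell_v^{\epsilon_v} \geq 1$. After $|V|$ such cuts the claim applies, so $F$ has
a CP proof of length at most $d-1 + 2Ws\Gamma^{j-1}$. By
Corollary~\ref{cor:face}, at most $d + 2Ws\Gamma^{j-1}$ cuts make
$\ell_\epsilon \leq b-1$ valid on the current set.

After the last round, $\ell_\epsilon \leq 0$ for all $\epsilon$. The functions
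for two complementary vectors add up to $|V| > 0$, so the current set is empty.
The total number of cuts is at most
\[
dW \cdot 2^{d-1} \cdot \big(d + 2Ws\Gamma^{j-1}\big)
\leq dW \cdot 2^{d-1} \cdot 2dWs\Gamma^{j-1} = s\Gamma^j.
\]
This completes the induction, and the theorem follows by taking
$j = \lceil \log s/\log d \rceil$.
\end{proof}

\end{document}
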